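\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\OO{{\mathcal O}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\I{{\mathcal I}}
\def\J{{\mathcal J}}
\def\K{{\mathcal K}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\Y{{\mathcal Y}}
\def\sH{{\mathsf H}}
\def\bT{{\mathbf T}}
\def\bQ{{\mathbf Q}}
\def\bR{{\mathbf R}}
\def\pr{{\rm pr}}
\def\rk{\operatorname{rk}}
\def\Supp{\operatorname{Supp}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Green's theorem in higher dimension]{Green's theorem on syzygies in higher dimension and a characterization of jacobians}
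\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an ample line bundle on a smooth complex projective variety, $d$ the least degree of a curve, and $\gamma$ the largest arithmetic genus of a curve of degree $d$. We prove that, for large $n$, the line bundle $H^n$ satisfies property $N_p$ whenever $nd\ge 2\gamma+1+p$, and that this inequality is also necessary if $\gamma\ge1$. This gives the exact range of $N_p$ for all high powers of any polarization on an abelian variety. It follows that syzygies detect jacobians: for $n$ larger than a constant depending only on $g$, a simple principally polarized abelian variety of dimension $g$ is a jacobian if and only if $n\Theta$ fails $N_{(n-2)g}$.
\end{abstract}
\maketitle

\section{Introduction}

A very ample line bundle satisfies \emph{property $N_p$} if it is normally generated and the first $p$ steps of the resolution of the homogeneous ideal are the simplest possible: quadratic equations, followed by linear syzygies. On a curve of large degree one knows exactly for which $p$ this holds. In higher dimension the general results give only the order of magnitude of the last such $p$.

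Alvarado and Pareschi \cite{AP} proposed to characterize special principally polarized abelian varieties (p.p.a.v.'s) by the failure of properties of this kind, as one does for special curves. They did so for products with an elliptic factor. In this paper we compute the exact range of $N_p$ for high powers of a polarization, on a class of varieties containing all abelian varieties. For p.p.a.v.'s the answer singles out jacobians.

\subsection{The range of property $N_p$}
Let $H$ be an ample line bundle on a smooth complex projective variety $X$. By a \emph{curve} we mean an integral closed subscheme of dimension one. We set
\[
d=\min\{H\cdot C\mid C\subset X\text{ a curve}\},\qquad
\gamma=\max\{p_a(C)\mid H\cdot C=d\}.
\]

\begin{theoremalpha}\label{A}
For all sufficiently large $n$ the following hold.
\begin{enumerate}
\item If $nd\ge 2\gamma+1+p$, then $H^n$ satisfies $N_p$.
\item If $\gamma\ge1$ and $nd\le 2\gamma+p$, then $H^n$ does not satisfy $N_p$.
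\end{enumerate}
\end{theoremalpha}

The condition $\gamma\ge 1$ is automatic when $X$ contains no rational curves. No assumption is made on the curves of degree $d$: they may be singular and move in arbitrary families.

Recall that a line bundle is \emph{$(p+1)$-very ample} if its sections separate every finite subscheme of length $p+2$. In the setting of Theorem \ref{A}, secant spaces are the only obstruction to linear syzygies.

\begin{corollaryalpha}\label{B}
Assume $\gamma\ge1$. For all sufficiently large $n$ and all $p\ge0$, the line bundle $H^n$ satisfies $N_p$ if and only if it is $(p+1)$-very ample.
\end{corollaryalpha}

\noindent\emph{Theorems of Green, Green--Lazarsfeld, Ein--Lazarsfeld and Park.}
Green proved that a line bundle of degree at least $2\gamma+1+p$ on a smooth curve of genus $\gamma$ satisfies $N_p$ \cite[Theorem 4.a.1]{G1}. Green and Lazarsfeld described the failure in degree $2\gamma+p$ in terms of secant spaces \cite{GL}. Theorem \ref{A} and Corollary \ref{B} say that the large degree case of these results holds, with the same numbers, in every dimension. Previously, lower bounds linear in $n$ for the range of $N_p$ were given in \cite{G2,EL1,Pk}, and upper bounds linear in $n$ in \cite{EL2}. These do not determine the leading coefficient.

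\subsection{Jacobians}
Let $(A,\Theta)$ be a p.p.a.v.\ of dimension $g$. By the Matsusaka--Ran criterion (\cite{R}, \cite[\S11.8]{BL}), a curve generating $A$ has degree at least $g$. Equality holds only if the curve is smooth and $(A,\Theta)$ is its jacobian. Thus $d=\gamma=g$ for a simple jacobian, and $d>g$ for every other simple p.p.a.v.

\begin{theoremalpha}\label{C}
There is an integer $n_0(g)$ such that, for every $n\ge n_0(g)$ and every simple p.p.a.v.\ $(A,\Theta)$ of dimension $g$, the following are equivalent:
\begin{enumerate}
\item $(A,\Theta)$ is the jacobian of a smooth curve;
\item $\OO_A(n\Theta)$ does not satisfy $N_{(n-2)g}$;
\item $\OO_A(n\Theta)$ does not satisfy $N_{ng}$.
\end{enumerate}
\end{theoremalpha}

The failure of $N_p$ is a determinantal condition on Koszul differentials, and a very general jacobian is simple. Hence the closure of the jacobian locus in $\mathcal A_g$ is an irreducible component of the determinantal locus defined by (2).

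\smallskip
\noindent\emph{Pareschi's theorem and Theorem \ref{C}.}
Pareschi proved Lazarsfeld's conjecture that on an abelian variety $H^n$ satisfies $N_p$ for $n\ge p+3$ \cite{P}. This bound is Green's inequality with $d=\gamma=1$. There are refinements in terms of base divisors \cite{PP1}, Seshadri constants \cite{LPP} and the base point freeness threshold \cite{Ca}. As noted in \cite{AP}, this threshold is the same for all p.p.a.v.'s, so it cannot tell them apart. Theorem \ref{A} shows that for large $n$ the relevant invariant is $d$. For simple p.p.a.v.'s it enlarges Pareschi's range asymptotically by a factor of at least $g$.

Two related characterizations are known. Jacobians are detected by finite sets in special position with respect to $2\Theta$ \cite{PP2}. Hyperelliptic jacobians of dimension at least $4$ are detected by their Seshadri constant; this conjecture of Debarre, discussed in \cite{AP}, was recently proved in \cite{GS}.

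\subsection{The method}
We compute Koszul cohomology on cartesian powers of $X$, following \cite{G2,ELY}. The number of factors grows with $n$, so Serre vanishing does not apply directly. We therefore mark a bounded number of factors and keep the antisymmetry in the others. The main point is that a cohomology class cannot be concentrated on a finite scheme, nor, in the range of Theorem \ref{A}, on a curve of degree $d$. A commutative algebra argument turns this into a descent to groups with fewer factors. Its use of Grassmannians is modelled on the rank stratification of Sam and Snowden \cite{SS}. On a single curve we use a variant of Green's vanishing theorem \cite[Theorem 3.a.1]{G1}. To pass to families we use the Knudsen--Mumford expansion \cite{KM} and partial ampleness arguments in the style of \cite{So,T}.

\section{Notation, terminology and basic facts}\label{basic}

We work over $\mathbb C$. We write $\F(t)=\F\otimes H^t$, and fix $c_0$ with $H^{c_0}$ very ample. The bundle $H^{\boxtimes j}$ descends to an ample line bundle $H_j$ on the symmetric product $X^{(j)}$. Pullbacks by projections are often omitted.

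\begin{enumerate}
\item\label{ker}\emph{Kernel bundles.} For a globally generated line bundle $L'$, let $M_{L'}$ be the kernel of $H^0(L')\otimes\OO_X\to L'$. We put
\[
L=H^n,\qquad V=H^0(X,L),\qquad M=M_L .
\]
The Koszul differential $\partial$ identifies $(\wedge^{l}V\otimes\OO_X)/\wedge^lM$ with $\wedge^{l-1}M\otimes L$. Property $N_p$ holds if $H^1(\wedge^kM\otimes L^i)=0$ for $k\le p+1$ and $i\ge1$ \cite[\S1]{EL1}.

\medskip
\item\emph{Sequences.} Many objects will depend on an index $\nu\in\mathbb N$, with $n=n_\nu\to\infty$. We omit the index. An assertion about a sequence is meant for all large $\nu$, and \emph{constant} means independent of $\nu$.

\medskip
\item\label{reg}\emph{Regularity.} Let $Z$ be a projective scheme with a very ample $\OO_Z(1)$. On $X$ we use $H^{c_0}$, and on subschemes of products we use external products. A sequence of coherent sheaves is \emph{tame} if its Castelnuovo--Mumford regularity is bounded above. There is a constant $c$ such that:
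\begin{enumerate}
\item an $r$-regular sheaf has a left resolution whose $i$-th term is a sum of copies of $\OO_Z(-r-ic)$, and whose $i$-th syzygy sheaf is $(r+ic)$-regular \cite[\S3]{Ar};
\item consequently, if $\F$ is $r$-regular and locally free and $\G$ is $r'$-regular, then $\F\otimes\G$ is $(r+r'+c\dim Z)$-regular.
\end{enumerate}
Fujita's theorem says that Serre vanishing holds uniformly after twisting by arbitrary nef line bundles \cite[Theorem 1.4.35]{L}. From it and (a) one gets:
\begin{enumerate}
\setcounter{enumii}{2}
\item given $\phi:Z\to Z'$, a tame $\F$, an ample $N$ on $Z$ and $r\in\mathbb Z$, for all $a$ beyond a constant the sheaf $\F\otimes N^a$ has no higher direct images and $\phi_*(\F\otimes N^a)$ is $r$-regular;
\item if $\G$ is a fixed sheaf on $Z\times Z'$ and $N'$ is ample on $Z'$, then $\G\otimes N'^{\,n}$ has no higher direct images on $Z$, and its direct image is tame.
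\end{enumerate}
By (d), applied to the ideal $\I_\Delta$ of the diagonal, $M$ is tame. We fix $a_0\ge0$ such that $M$ is a quotient of a sum of copies of $H^{-a_0}$, with tame kernel.

\medskip
\item\label{hilb}\emph{Base schemes.} Fix $t_*$ such that, for $t\ge t_*$, the bundle $H^t$ separates all finite subschemes of length at most $c_0(d+1)$. Let $e\in\{d,d+1\}$, and let $Y$ be a one-dimensional subscheme of degree at least $e$ without isolated or embedded points. Let $h_Y(t)$ be the number of conditions it imposes on $H^0(H^t)$. Cutting with a general member of $|H^{c_0}|$ gives $h_Y(t)\ge h_Y(t-c_0)+c_0e$ for $t\ge t_*$. Hence
\[
h_Y(t)\ge e(t-t_*).
\]
Now let $\I$ be the base ideal of a subspace of $H^0(H^t)$ of codimension less than $e(t-t_*)$. It follows that $\I$ has finite colength in an ideal $\J$, where either $\J=\OO_X$, or $e=d+1$ and $\J$ is the ideal of a curve of degree $d$. The same holds over any algebraically closed extension of $\mathbb C$.

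\medskip
\item\label{fam}\emph{Families.} A \emph{family} is a closed subscheme $\Y\subset S\times X$, flat over a projective scheme $S$, with connected fibres of dimension one and degree $d$. Each fibre is a curve of degree $d$, possibly with embedded points. Curves of degree $d$ are bounded, so the closure of their locus in the Hilbert scheme carries a family containing all of them.

We denote by $f:\Y\to S$ the projection and by $N$ a very ample line bundle on $S$. For large $n$ we have vector bundles
\[
V_\Y=f_*(L|_\Y),\qquad M_\Y=\ker(f^*V_\Y\to L|_\Y),\qquad W=\ker(V\otimes\OO_S\twoheadrightarrow V_\Y).
\]
Let $\lambda$ be the pullback to $S$ of the hyperplane bundle of the space of Chow forms with respect to $H^{c_0}$. It is globally generated. The theorem of Knudsen and Mumford \cite[Theorem 4]{KM} gives, for $n=c_0n'+i$ with $0\le i<c_0$,
\begin{equation}\label{KM}
\det V_\Y\cong\lambda^{\binom{n'}2}\otimes Q_i^{\,n'}\otimes Q_i',
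\end{equation}
where the line bundles $Q_i,Q'_i$ depend only on $i$.

\medskip
\item\label{sec}\emph{Secant spaces.} Suppose that $L$ satisfies $N_p$, $p\ge1$, and that a linear space $\Lambda$ of dimension at most $p$ meets $X$ in a finite scheme. Then this scheme has length at most $\dim\Lambda+1$ \cite[Theorem 1.1]{EGHP}.
\end{enumerate}

\section{Proof of Theorem \ref{A}}

We first prove part (2). Let $C$ be a curve of degree $d$ and arithmetic genus $\gamma\ge1$, and let $p=nd-2\gamma$. For large $n$ there is an injection $\omega_C\to L|_C$. Its image is $\I_{Z/C}\otimes L$, where $Z$ has length $\chi(L|_C)-\chi(\omega_C)=p+2$. Since $H^1(\omega_C)\neq0=H^1(L|_C)$, the span of $Z$ has dimension at most $p$.

On the other hand, for large $n$ a curve of degree $d$ spans a space of dimension at least $nd-\gamma>p$. By \S\ref{basic}(\ref{hilb}), so does every other curve. Hence linear spaces of dimension at most $p$ meet $X$ in finite schemes, and $N_p$ fails by \S\ref{basic}(\ref{sec}).

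This also reduces Corollary \ref{B} to part (1). For $p\ge nd-2\gamma$ both properties fail. For smaller $p$, part (1) gives $N_p$, and then \S\ref{basic}(\ref{sec}) gives $(p+1)$-very ampleness.

\subsection{First reduction}
For integers $k\ge0$ and $b$ we put
\[
\sH^q(n,k,b)=H^q(X,\wedge^kM\otimes L(-b)),\qquad \sigma=nd-k-(d+\tfrac12)b .
\]
Let $q\ge1$. A sequence $(n,k,b)$ is \emph{$q$-admissible} if $b$ is bounded below, $k/n\to d$, and one of the following holds:
\begin{enumerate}
\item[(i)] $q\ge2$ and $\sigma$ is bounded below;
\item[(ii)] $\sigma\to+\infty$;
\item[(iii)] $b$ and $nd-k$ are constant, $b\le0$ and $nd-k\ge2\gamma$.
\end{enumerate}
In all cases $b=o(n)$. A $q$-admissible sequence remains so if $k$ or $b$ is decreased by a constant. It is also $(q+1)$-admissible. The main statement is the following.

\begin{theorem}\label{descent}
Let $q\ge1$, and let $(n,k,b)$ be a sequence with $k\to\infty$ such that
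\begin{equation}\label{hyp}
\sH^{q'}(n,k-i,b+c)=0\quad\text{for all $q'>q$ and all constants $i,c\ge0$.}
\end{equation}
Let $e=d$, or let $e=d+1$ and assume that the sequence is $q$-admissible. Then, for every constant $t>t_*$, the group $\sH^q(n,k,b)$ is a quotient of a sum of copies of
\[
\sH^q\bigl(n,\;k-e(t-t_*),\;b+t+a_0\bigr).
\]
\end{theorem}

This implies Theorem \ref{A}(1) in three steps. The first two go by descending induction on $q$, starting from $q>\dim X$. The inductive hypothesis supplies \eqref{hyp}.

\smallskip
\noindent\emph{Step 1. For $0<\varepsilon<d$ there is $C$ such that $\sH^q(n,k,b)=0$ whenever $q\ge1$, $n\ge C$ and $(d-\varepsilon)(n-b)-k\ge C$.}

Otherwise, for each $\nu$ there is $n\ge\nu$ with a nonzero group satisfying $(d-\varepsilon)(n-b)-k\ge\nu$. For this $n$ choose such a group with $k$ minimal. Then $k\to\infty$, because each fixed exterior power of $M$ is tame. Apply Theorem \ref{descent} with $e=d$, and with $t$ so large that $d(t-t_*)\ge(d-\varepsilon)(t+a_0)$. We get a nonzero group satisfying the same inequality with smaller $k$, a contradiction.

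\smallskip
\noindent\emph{Step 2. Let $q\ge2$ and $s\in\mathbb Z$. For large $n$, we have $\sH^q(n,k,b)=0$ whenever $b\ge0$ and $\sigma\ge s$. For $q=1$ the same holds for some $s=s_0$.}

Otherwise we find a sequence of nonzero groups with $b\ge0$ and $\sigma\ge s$ (respectively $\sigma\ge\nu$ if $q=1$). Again take $k$ minimal for each $n$. By Step 1, for every $\varepsilon$,
\[
(d-\varepsilon)(n-b)-O(1)\le k\le nd-(d+\tfrac12)b+O(1).
\]
Hence $b=o(n)$ and $k/n\to d$, so the sequence is $q$-admissible. Apply Theorem \ref{descent} with $e=d+1$. It changes $\sigma$ by
\begin{equation}\label{gain}
(d+1)(t-t_*)-(d+\tfrac12)(t+a_0),
\end{equation}
which tends to $+\infty$ with $t$. This contradicts the minimality of $k$.

\smallskip
\noindent\emph{Step 3.} We must show that $H^1(\wedge^kM\otimes L^i)=0$ for $k\le nd-2\gamma$ and $i\ge1$. Step 1 covers $i\ge2$. Step 2 covers $i=1$ and $nd-k\ge s_0$. Each of the finitely many remaining values of $nd-k$ gives a sequence $(n,k,0)$ of type (iii), which satisfies \eqref{hyp} by Step 2. Apply Theorem \ref{descent} with $e=d+1$, and with $t$ such that \eqref{gain} is at least $s_0$. Then $\sH^1(n,k,0)$ is a quotient of groups that vanish by Step 2.

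\subsection{Second reduction}
Fix $q$, $e$, $t$ and a sequence as in Theorem \ref{descent}, and put $m=k+1$. By \eqref{hyp} and \S\ref{basic}(\ref{reg})(a),
\begin{equation}\label{tamevan}
H^{>q}(\F\otimes\wedge^{k-i}M\otimes L(-b))=0\quad\text{for $\F$ tame and $i\ge0$ constant.}
\end{equation}

On $X\times X^j$, with coordinates $(x_0,\dots,x_j)$, let $\I_j=\bigotimes_{i=1}^j\pr_{0i}^*\I_\Delta$. Since $\I_\Delta$ and $\OO_\Delta$ are flat over the first factor, $\I_j$ is an ideal sheaf and equals the derived tensor product. For a coherent sheaf $\cP$ on $X^j$, with $j$ constant, define
\[
\Psi(\cP)=\bR\pr_{0*}\Bigl((\OO/\I_m)\otimes^{\mathbf L}\bigl((\cP\boxtimes\OO_{X^{m-j}})\otimes L^{\boxtimes m}\bigr)\Bigr)^{\rm sgn}\in D^b(X).
\]
Here sgn denotes the anti-invariant part for permutations of the last $m-j$ factors. By the K\"unneth formula, $\Psi(\cP)$ is the cone of
\begin{equation}\label{cone}
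\bR\pr_{0*}(\I_j\otimes^{\mathbf L}\cP\otimes L^{\boxtimes j})\otimes\wedge^{m-j}M\longrightarrow\bR\Gamma(\cP\otimes L^{\boxtimes j})\otimes\wedge^{m-j}V\otimes\OO_X .
\end{equation}

We call $\cP$ \emph{elementary} if $\cP=H^{c_1}\boxtimes\dots\boxtimes H^{c_j}$ for some integers $c_i$. In this case put
\[
G=\bigotimes_i H^0(L(c_i))\otimes\OO_X,\qquad G^0=\bigotimes_i M_{L(c_i)},\qquad
\E^l=\frac{G\otimes\wedge^lV}{G^0\otimes\wedge^lM}.
\]
Then $\Psi(\cP)=\E^{m-j}$, and there are exact sequences of vector bundles
\begin{gather}
0\to (G/G^0)\otimes\wedge^lM\to\E^l\to G\otimes\wedge^{l-1}M\otimes L\to0,\label{E1}\\
0\to G^0\otimes\wedge^{l-1}M\otimes L\to\E^l\to (G/G^0)\otimes\wedge^lV\to0.\label{E2}
\end{gather}
The bundle $(G/G^0)\otimes L^{-1}$ is tame, because it is filtered by tensor products of trivial bundles, kernel bundles and one $H^{c_i}$. Thus \eqref{tamevan} and \eqref{E1} give
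\begin{equation}\label{Evan}
H^{>q}(\F\otimes\E^{m-j-i}(-b))=0\quad\text{for $\F$ tame and $i\ge0$ constant.}
\end{equation}

Any $\cP$ has a left resolution by sums of elementary sheaves, and \eqref{cone} bounds the cohomological dimension of $\Psi$ independently of $\nu$. So $H^{>q}(\Psi(\cP)(-b))=0$ for every $\cP$. We set
\[
T_\nu(\cP)=H^q(X,\Psi(\cP)(-b)),\qquad T(\cP)=\prod_\nu T_\nu(\cP)\Big/\bigoplus_\nu T_\nu(\cP).
\]
Then $T$ is a right exact functor on coherent sheaves on $X^j$, compatible with permutations of the factors. For $j=0$ we have $T_\nu(\OO_{X^0})=\sH^q(n,k,b)$.

\begin{lemma}\label{prop}
\begin{enumerate}
\item Antisymmetrization gives natural surjections $T(\cP\boxtimes\OO_{X^i})\to T(\cP)$. They are compatible with composition and anti-invariant under permutations of the last $i$ factors.
\item If $\cP$ is the direct image of a sheaf on a diagonal $\{x_i=x_{i'}\}\subset X^j$, then the transposition $(i\,i')$ acts as the identity on $T(\cP)$.
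\item Assume that the sequence is $q$-admissible, and let $\Y\subset S\times X$ be a family. There is a constant $a>0$ such that, for all $j$ and $\cP$, the natural map
\[
T\bigl(\cP\boxtimes\pr_{X*}(\I_\Y\otimes N^a)\bigr)\to T(\cP)\otimes H^0(S,N^a)
\]
is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear from the definition. Part (3) is proved in \S\ref{curves}.

For (2), right exactness allows us to assume that the sheaf on the diagonal is elementary. The transposition acts trivially on the target of \eqref{cone}. So the anti-invariant part of $\Psi(\cP)$ has the form
\[
G^0\otimes\bR\pr_{0*}\bigl(\mathcal D\otimes\pr_1^*L^2(c)\bigr)\otimes\wedge^{m-j}M\,[1].
\]
Here $G^0$ comes from the other $j-2$ factors, and $\mathcal D$ is the anti-invariant part of $\I_\Delta\otimes^{\mathbf L}\I_\Delta$. The complex $\mathcal D$ is fixed, lies in degrees $\le0$, and is supported on $\Delta$. Hence the displayed complex lies in negative degrees, and its cohomology sheaves are of the form $\F\otimes\wedge^{m-j}M\otimes L$ with $\F$ tame. We conclude by \eqref{tamevan}.
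\end{proof}

Put $U=H^0(H^t)$ and $F=H^{-t}$. A tensor $\theta\in U^{\otimes i}$ is a map $F^{\boxtimes i}\to\OO_{X^i}$. By Lemma \ref{prop}(1) it induces maps
\[
\mu_\theta:T(F^{\boxtimes(j+i)})\to T(F^{\boxtimes j}).
\]
We have $\mu_{\theta\otimes\theta'}=\mu_\theta\circ\mu_{\theta'}$, and permuting the factors of $\theta$ does not change the image of $\mu_\theta$.

\begin{lemma}\label{gen}
For all $j\ge0$ and $0\le r\le e(t-t_*)$, the images of the maps $\mu_\theta$ with $\theta\in\wedge^rU$ span $T(F^{\boxtimes j})$.
\end{lemma}

Let us deduce Theorem \ref{descent} from this. Take $r=e(t-t_*)$, and form $G$ and $\E^l$ for $\cP=F^{\boxtimes r}$. An element $\theta=u_1\wedge\dots\wedge u_r$ defines a map $G\to\wedge^rV\otimes\OO_X$. It factors through the symmetric power and sends $v^{\otimes r}$ to $u_1v\wedge\dots\wedge u_rv$. Lemma \ref{gen} with $j=0$ says that
\[
\wedge^rU\otimes\E^{m-r}\to\wedge^kM\otimes L,\qquad \theta\otimes y\otimes\beta\mapsto\partial(\theta(y)\wedge\beta),
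\]
is surjective on $H^q$ after twisting by $H^{-b}$.

The same is true of the multiplication map $\E^1\otimes\wedge^{k-r}M\to\E^{m-r}$. Indeed, by \eqref{E1} it is surjective and its kernel is a direct summand of $(G/G^0)\otimes M\otimes\wedge^{k-r}M$, to which \eqref{tamevan} applies. The composite of the two maps is $\psi\wedge{\rm id}$, where
\[
\psi:\wedge^rU\otimes\E^1\to\wedge^rM\otimes L,\qquad\theta\otimes y\otimes w\mapsto\partial(\theta(y)\wedge w).
\]

Next, view $\theta\in\wedge^rU$ as a section in the variables $x_0,\dots,x_{r-1}$. It lies in $\I_{r-1}$, so it multiplies $\pr_{0r}^*\I_\Delta$ into $\I_r$. Twisting by $L^{\boxtimes r}$, pushing forward and antisymmetrizing, we get
\[
\zeta:\wedge^rU\otimes H^0(L(-t))^{\otimes(r-1)}\otimes M(-t)\to\wedge^rM .
\]
This map comes from a fixed map of sheaves on $X\times X^{(r)}$, so its kernel is tame by \S\ref{basic}(\ref{reg})(d). Its image $\mathcal Z$ is spanned by the elements $u_1v\wedge\dots\wedge u_{r-1}v\wedge w$, where the $u_i$ are local sections of $M_{H^t}$ and $w$ is a local section of $M$.

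Since $M_{H^t}$ has corank one, $\wedge^rU\otimes\OO_X$ is locally spanned by elements $\theta=u_1\wedge\dots\wedge u_{r-1}\wedge u$ with the $u_i$ in $M_{H^t}$. For these,
\[
\psi(\theta\otimes v^{\otimes r}\otimes w)=\pm\,u_1v\wedge\dots\wedge u_{r-1}v\wedge\partial(uv\wedge w).
\]
Thus $\psi$ takes values in $\mathcal Z\otimes L$, and $\sH^q(n,k,b)$ is a quotient of $H^q(\mathcal Z\otimes\wedge^{k-r}M\otimes L(-b))$. Finally, $\mathcal Z$ is a quotient of a sum of copies of $H^{-t-a_0}$ with tame kernel. Theorem \ref{descent} follows from \eqref{tamevan}.

\subsection{Proof of Lemma \ref{gen}}
The case $r=0$ is trivial. We assume the statement for $r=\rho<e(t-t_*)$ and prove it for $\rho+1$. We may suppose $\rho\le\dim U$, since otherwise all the spaces $T(F^{\boxtimes j})$ are zero.

To treat all $j$ at once, put
\[
\bT(\cQ)=\prod_{j\ge0}T(F^{\boxtimes j}\boxtimes\cQ),\qquad \bT_0=\bT(\OO_{X^0}).
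\]
The functor $\bT$ is right exact. It satisfies Lemma \ref{prop}, because the constant in part (3) does not depend on $\cP$. We extend it to quasi-coherent sheaves by direct limits. It then commutes with cokernels and direct sums. Thus, for a $\mathbb C$-algebra $R'$, it sends sheaves on $X^i_{R'}$ to $R'$-modules and commutes with extension of scalars.

Let $R=\bigoplus_aS_{(a^\rho)}U$ be the Pl\"ucker ring of the Grassmannian of codimension $\rho$ subspaces of $U$. Let $\mathfrak K\subset R\otimes U$ be the module of sections of positive degree of the tautological subbundle. By the Borel--Weil theorem, $\mathfrak K_a=S_{(a^\rho,1)}U$. Consider the graded $R$-module
\[
\bQ=\operatorname{coker}\bigl(\mathfrak K\otimes\bT(F)\to R\otimes\bT_0\bigr),
\]
where the map is induced by the $\mu_u$, $u\in U$. We first show that a power of $R_+$ annihilates $\bQ$.

\smallskip
\noindent\emph{(a) For every prime $\mathfrak p\ne R_+$ there is $z\notin\mathfrak p$ with $(\bQ/\mathfrak p\bQ)_z=0$.}

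Over the algebraic closure of the fraction field of $R/\mathfrak p$, the module $\mathfrak K$ gives a subspace of $U$ of codimension $\rho$. Let $\I\subset\J$ be as in \S\ref{basic}(\ref{hilb}). We spread these ideals out over a finitely generated algebra $R'$, faithfully flat over some $(R/\mathfrak p)_z$. We can arrange that $\J/\I$ is filtered by the structure sheaves of $\ell$ sections. If $\J\ne\OO$, we can also arrange that $\J$ is pulled back from a family $\Y$, and that a section of $N$ trivializes its pullback. We have
\[
\bQ\otimes_RR'=\operatorname{coker}\bigl(\bT(\I)\to R'\otimes\bT_0\bigr),
\]
and we must show that this is zero.

By Lemma \ref{prop}(1) or (3), the map $\bT(\cQ\boxtimes\J)\to R'\otimes\bT(\cQ)$ is surjective for every $\cQ$. Iterating, with external products now taken over $R'$, we get a surjection
\[
\bT(\J^{\boxtimes(\ell+1)})\to R'\otimes\bT_0 .
\]
It remains surjective on the anti-invariant part of the source.

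The sheaf $(\J/\I)^{\boxtimes(\ell+1)}$ has an equivariant filtration by direct sums of external products of $\ell+1$ of our $\ell$ structure sheaves. Each such product has a repeated factor. By Lemma \ref{prop}(2) and right exactness, the anti-invariant part of $\bT((\J/\I)^{\boxtimes(\ell+1)})$ is zero. Hence every anti-invariant element of $\bT(\J^{\boxtimes(\ell+1)})$ comes from the groups $\bT(\J\boxtimes\dots\boxtimes\I\boxtimes\dots\boxtimes\J)$. Each of these maps into the image of $\bT(\I)$. This proves (a).

\smallskip
\noindent\emph{(b) In the situation of (a), $z^c\bQ\subset\mathfrak p\bQ$ for some $c$.}

Call a pair $(j,\nu)$ \emph{$c$-good} if $z^c\otimes T_\nu(F^{\boxtimes j})$ lies in the sum of $\mathfrak p_{\le c^2}\otimes T_\nu(F^{\boxtimes j})$ and the image of $\mathfrak K_{\le c^2}\otimes T_\nu(F^{\boxtimes(j+1)})$. The subscript denotes the finite dimensional space of elements of degree at most $c^2$. It suffices to find $c$ such that, for every $j$, all but finitely many pairs $(j,\nu)$ are $c$-good.

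Suppose there is no such $c$. For each $c$ choose an infinite set of pairs $(j_c,\nu)$ that are not $c$-good; we can take these sets pairwise disjoint. Choosing a witness for each of these pairs defines an element $\xi\in\bT_0$. By (a), some $z^{c'}\otimes\xi$ lies in the sum of $\mathfrak p\otimes\bT_0$ and the image of $\mathfrak K\otimes\bT(F)$. Multiplying by $z^{c-c'}$ expresses $z^c\otimes\xi$ in this way with degrees $O(c)$. For large $c$ this contradicts the choice of $\xi$.

\smallskip
\noindent\emph{(c) We have $R_a\bQ=0$ for some $a>0$.}

Consider the set of ideals $\mathfrak a\subset R$ such that $R_+^c\bQ\subset\mathfrak a\bQ$ for some $c$. It contains $R_+$ and is closed under products and enlargements. If it did not contain $0$, an ideal maximal outside it would be a prime $\mathfrak p\ne R_+$. By (b), $(\mathfrak p,z^c)\bQ=\mathfrak p\bQ$, which contradicts maximality.

\smallskip
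\noindent\emph{(d) Conclusion.} Fix $j$, and let $D\subset T(F^{\boxtimes j})$ be the span of the images of the $\mu_\theta$ with $\theta\in\wedge^{\rho+1}U$. By Schur--Weyl duality, the image of $\mu_\theta$ lies in $D$ whenever $\theta\in U^{\otimes i}$ lies in an isotypic component with more than $\rho$ rows.

By the inductive hypothesis, applied $a$ times, $T(F^{\boxtimes j})$ is spanned by the images of the $\mu_\theta$ with $\theta\in(\wedge^\rho U)^{\otimes a}$. This representation is the sum of $R_a$ and of components with more than $\rho$ rows. So it remains to treat $\theta\in R_a\subset U^{\otimes a\rho}$. By (c), the map
\[
\mathfrak K_a\otimes T(F^{\boxtimes(j+a\rho+1)})\to R_a\otimes T(F^{\boxtimes(j+a\rho)})
\]
is surjective. Hence the image of $\mu_\theta$ lies in the span of the images of the $\mu_\kappa$ with $\kappa\in\mathfrak K_a\subset U^{\otimes(a\rho+1)}$. Since $\mathfrak K_a$ has $\rho+1$ rows, these lie in $D$. \qed

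\section{Curves of minimal degree and proof of Lemma \ref{prop}(3)}\label{curves}

For a family $\Y$ and an elementary sheaf $\cP$ on $X^j$, we consider the vector bundles on $\Y$
\[
\E^l_\Y=(G\otimes\wedge^lV_\Y)/(G^0\otimes\wedge^lM_\Y).
\]
We prove a vanishing theorem for them, first on one fibre and then on the total space.

\subsection{A single fibre}
In the next lemma, $G$ and $G^0$ may be formed with any globally generated line bundles $L_1,\dots,L_j$ in place of the $L(c_i)$.

\begin{lemma}\label{one}
Let $Y$ be a fibre of a family, $C=Y_{\rm red}$, and $\ell$ the length of the nilradical of $\OO_Y$. Let $h=\dim V_Y-l$, and assume that each $L_i$ separates any $h$ distinct points. If $B$ is a line bundle with
\begin{equation}\label{holes}
h^1(C,B)\le\max(h-\ell-j,0),
\end{equation}
then $H^1(Y,\E_Y^l\otimes B)=0$.
\end{lemma}

\begin{proof}
Restriction to $C$ does not change $H^1$, and $\E^l_Y|_C$ is filtered by copies of $\E_C^{l-i}$ with $0\le i\le\ell$. So we may assume $Y=C$. The map
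\[
H^0(G)\otimes\wedge^lV_C\otimes H^1(B)\to H^1(\E^l_C\otimes B)
\]
is surjective, and we show that it is zero. We may assume $h\ge j+h^1(B)$.

The space $\wedge^lV_C$ is spanned by the lines $\det H^0(C,L(-D))$, where $D$ is a sum of $h$ general points. Given $D$, each $H^0(L_i)$ is spanned by sections that are nonzero at no more than one point of $D$. Hence $H^0(G)\otimes\wedge^lV_C$ is spanned by decomposable tensors all of whose factors vanish on a divisor $D_0\le D$ of degree at least $h-j$.

Such a tensor gives a section of $\E^l_C$ vanishing on $D_0$. The induced map on $H^1(B)$ therefore factors through $H^1(B(D_0))$. This group is zero, because $D_0$ consists of at least $h^1(B)$ general points.
\end{proof}

\subsection{A linear bound in families}
Fibrewise vanishing gives vanishing on $\Y$ after a twist by a large power of $N$. We need this power to be $o(n^2)$, so that \eqref{KM} can absorb it. In this subsection $S$ is integral.

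\begin{lemma}\label{linear}
Fix $\cP$, $h$ and a power $B$ of $H$ such that \eqref{holes} holds on every fibre. Let $l=\rk V_\Y-h$. There is $C$ such that, for $n\ge C$ and $a\ge Cn$,
\[
H^{>0}\bigl(\Y,\E_\Y^l\otimes(\det V_\Y)^{-1}\otimes B\otimes N^a\bigr)=0 .
\]
\end{lemma}

\begin{proof}
Form $G$ and $G^0$ with $L_i=H^{n'+c_i}$, where $n'$ is a second large parameter. Then
\[
\E_\Y^l\otimes(\det V_\Y)^{-1}=\frac{G\otimes\wedge^hV_\Y^\vee}{G^0\otimes\ker(\wedge^hV_\Y^\vee\to\wedge^hM_\Y^\vee)} .
\]
We first express the direct image of this bundle through a complex independent of $n$ and $n'$.

On $\Y\times X$ consider the structure sheaf of $\Y\times_S\Y$ and the ideal of the diagonal in it. Both are flat over $\Y$, hence perfect. Twisted by $L$ on the second factor, they push forward to $f^*V_\Y$ and $M_\Y$. Dualize them, tensor with $\omega_X[\dim X]$, take $h$-th external powers over $\Y$, and pass to anti-invariant parts on $\Y\times X^{(h)}$. We obtain a morphism $\mathcal A\to\mathcal A'$. By Serre duality, its twist by $H_h^{-n}$ pushes forward to $\wedge^hV_\Y^\vee\to\wedge^hM_\Y^\vee$.

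Complete it to a triangle $\mathcal A''\to\mathcal A\to\mathcal A'$. On $\Y\times X^j\times X^{(h)}$ take the cone of $\I_j\otimes\mathcal A''\to\mathcal A$, tensor it with $\cP\otimes B$, and push forward along $f$. This gives a bounded complex $\K$ on $S\times X^j\times X^{(h)}$, of finite Tor-dimension over $S$, such that
\begin{equation}\label{K}
\bR\pr_{S*}\bigl(\K\otimes(H^{n'})^{\boxtimes j}\otimes H_h^{-n}\bigr)=\bR f_*\bigl(\E_\Y^l\otimes(\det V_\Y)^{-1}\otimes B\bigr).
\end{equation}

Next we bound the supports of the cohomology sheaves of $\K$. Fix $s\in S$ and a large $n'$. Let $\K'$ be the direct image on $X^{(h)}$ of $\K_s\otimes(H^{n'})^{\boxtimes j}$, where $\K_s$ is the derived fibre. By Lemma \ref{one} and base change, $H^{>0}(\K'\otimes H_h^{-n})=0$ for all large $n$. Hence the Grothendieck dual of $\K'$ lies in degrees $\ge0$. By biduality, $\dim\Supp\mathcal H^{-i}(\K')\le i$, where negative dimension means empty.

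For large $n'$ this support is the projection of $\Supp\mathcal H^{-i}(\K_s)$. By Nakayama's lemma, a point of $\Supp\mathcal H^{-i}(\K)$ over $s$ lies in $\Supp\mathcal H^{-i'}(\K_s)$ for some $i'\le i$. So $\K$ lies in degrees $\le0$, and $\G=\mathcal H^{-i}(\K)$ has the following property:
\begin{quote}
$(*_i)$\quad the image of $\Supp\G$ in $S\times X^{(h)}$ has fibres of dimension at most $i$ over $S$.
\end{quote}

We claim that for any coherent sheaf $\G$ satisfying $(*_i)$ there is $C$ such that
\[
H^{>i}\bigl(\G\otimes N^a\otimes(H^{n'})^{\boxtimes j}\otimes H_h^{-n}\bigr)=0
\]
for $n'\ge C$, $n\in\mathbb Z$ and $a\ge C(1+\max(n,0))$. The lemma follows from the claim and \eqref{K}, with $n'=n$.

For $i=0$, the bundle $N\boxtimes H^{\boxtimes j}$ is ample on $\Supp\G$, and some $N^c\otimes H_h^{-1}$ is nef there. So Fujita's theorem applies.

For $i>0$, take a general section of a high power $H_h^c$. It is a nonzerodivisor on $\G$. It vanishes on no $i$-dimensional component of a fibre in $(*_i)$, because each such component imposes more than $\dim S$ conditions. Thus the cokernel of $\G\otimes H_h^{-c}\to\G$ satisfies $(*_{i-1})$. By induction on $i$, in the stated range of $a$ the group for $n$ injects into the group for $n-c$. Iterating, we reach very negative $n$, where Fujita's theorem applies again.
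\end{proof}

\begin{lemma}\label{quadr}
Let $(n,k,b)$ be $q$-admissible, $m=k+1$, and let $\cP$ be elementary on $X^j$. There is a sequence $a'=o(n^2)$ such that, for all $a\ge a'$,
\[
H^{\ge q}\bigl(\Y,\E_\Y^{m-j}(-b)\otimes(\det V_\Y)^{-1}\otimes N^a\bigr)=0 .
\]
\end{lemma}

\begin{proof}
In case (iii), $h=\rk V_\Y-m+j$ is constant. On each fibre,
\[
h-\ell-j=nd-p_a(C)-k\ge2\gamma-p_a(C)\ge p_a(C)\ge h^1(C,H^{-b}).
\]
So Lemma \ref{linear} applies. This is where Green's inequality is used.

For the other cases we use Lemma \ref{linear} with $j=0$, where the bundle is $\wedge^hM_\Y^\vee\otimes B$. For $B=H^{-s}$, condition \eqref{holes} holds as soon as $h-ds$ exceeds a constant. Hence there is $c_1$ such that, for each fixed $h$ and a suitable $C_h$, tensoring with
\[
\wedge^hM_\Y^\vee(c_1-\lfloor h/d\rfloor)\otimes N^{C_hn}
\]
does not increase regularity (see \S\ref{basic}(\ref{reg})(b)).

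Choose $h_0$ with $\lfloor h_0/d\rfloor-c_1\ge h_0/(d+\frac12)>0$. Any $\wedge^hM_\Y^\vee$ is a direct summand of a tensor product of copies of $\wedge^{h_0}M_\Y^\vee$ and one lower exterior power. So there is $C$ such that, for any sequence $h\ge0$,
\[
\wedge^hM_\Y^\vee(-s)\otimes N^{C(h+1)n}\quad\text{is tame for some }s\ge h/(d+\tfrac12)-O(1).
\]

As in \eqref{E1}, $\E^{m-j}_\Y$ is an extension of two bundles of the form $\F\otimes\wedge^{k-i}M_\Y\otimes L$, with $\F$ tame and $i$ constant. Moreover
\[
\wedge^{k-i}M_\Y\otimes L=\det V_\Y\otimes\wedge^hM_\Y^\vee,\qquad h=nd-k+O(1)=o(n),
\]
and this is zero if $h<0$. For $a\ge C(h+1)n+n$ we are therefore reduced to bundles $\F'(s-b)\otimes N^{a''}$, with $\F'$ tame, $a''\ge n$ and
\[
s-b\ge\sigma/(d+\tfrac12)-O(1).
\]
Resolve $\F'$ by \S\ref{basic}(\ref{reg})(a). When $s-b$ is large, all higher cohomology vanishes by Fujita's theorem. When $s-b$ is bounded, $H^{\ge2}$ vanishes by Serre vanishing on $S$, since $f$ has one-dimensional fibres. This covers cases (i) and (ii).
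\end{proof}

\subsection{Vanishing on families}
The bundle $\lambda$ need not be ample, because embedded points can move along a fixed curve. For this reason we argue by induction on the base.

\begin{proposition}\label{famvan}
Let $\Y\subset S\times X$ be a family and $\mathcal N$ a coherent sheaf on $S$. There is a constant $a_1$ such that
\[
H^q\bigl(\Y,\E_\Y^{m-j}(-b)\otimes\mathcal N\otimes N^a\otimes\lambda^{-u}\bigr)=0
\]
for all $q\ge1$, all $q$-admissible sequences, all elementary $\cP$, and all sequences $a\ge a_1$ and $0\le u=o(n^2)$.
\end{proposition}

\begin{proof}
We begin with an observation. Suppose the statement holds for $\mathcal N=\OO_S$. Then, for a sufficiently negative constant $r$, it also holds with $N^a$ replaced by any sequence of $r$-regular sheaves on $S$ or on $\Y$. This follows from \S\ref{basic}(\ref{reg})(a), since admissibility is preserved when $q$ increases or $b$ decreases by a constant.

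We use induction on $\dim\Supp\mathcal N$, for all families at once. By d\'evissage we may assume that $S$ is integral. It then suffices to treat one torsion free sheaf of rank one, since a twist of it embeds in any other, with torsion cokernel.

\smallskip
\noindent\emph{Suppose that $\lambda$ is big.} By \eqref{KM} and Fujita's theorem, $\det V_\Y\otimes\lambda^{-u}$ has regularity at most $Cn$ for $0\le u\le\binom{\lfloor n/c_0\rfloor}2$. By Lemma \ref{quadr} and \S\ref{basic}(\ref{reg})(a), the vanishing for $\mathcal N=\OO_S$ therefore holds for all such $u$ and all $a\ge a''$, where $a''=o(n^2)$.

Write $\lambda^c\cong N\otimes\OO_S(D)$ with $D$ effective. There are exact sequences
\[
0\to N^{a+1}\otimes\lambda^{-u-c}\to N^a\otimes\lambda^{-u}\to N^a\otimes\lambda^{-u}|_D\to0 .
\]
The inductive hypothesis applies to the last term. Using these sequences at most $a''$ times, we raise $a$ to $a''$ while $u$ remains $o(n^2)$. The inductive hypothesis covers all these steps simultaneously, because it allows arbitrary sequences $a$ and $u$.

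\smallskip
\noindent\emph{Suppose that $\lambda$ is not big.} Let $S'$ be the closure of the image of the rational map $s\mapsto(\Y_s)_{\rm red}$ to the Hilbert scheme, and let $\Y'$ be its universal family. Then $\dim S'<\dim S$.

Assume first that this map is a morphism $\phi:S\to S'$. By flatness $\phi^*\Y'\subset\Y$. Its ideal $\tau$ is nilpotent, flat over $S$, and has support finite over $S$. The bundle $V_\tau=f_*(\tau\otimes L)$ is tame and has constant rank, and $\E^{m-j}_\Y$ is filtered by the sheaves
\[
(\tau^s/\tau^{s+1})\otimes\wedge^iV_\tau\otimes\phi^*\E_{\Y'}^{m-j-i}.
\]
Twist by $N^a$ and push forward to $\Y'$. For $s=0$ we apply \S\ref{basic}(\ref{reg})(c) to $\phi$. For $s>0$ we apply it to $\Supp\tau\to\Y'$, noting that $N$ is ample on $\Supp\tau$. For $a$ beyond a constant there are no higher direct images, and we obtain $\E_{\Y'}^{m-j-i}$ tensored with an $r$-regular sheaf on $S'$ or on $\Y'$. Since $\lambda$ is pulled back from $S'$, the inductive hypothesis and the observation prove the statement for $\OO_S$.

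In general, let $\pi:\tilde S\to S$ be the graph of the rational map, and let $\tilde N$ be very ample on $\tilde S$. The statement holds on $\tilde S$. For a large constant $a_2$, the bundle $\tilde N^{a_2}$ has no higher direct images on $S$, and $\tilde N^{a_2}\otimes\pi^*N^a$ is $r$-regular for all $a\ge0$. The observation and flat base change give the statement for $\mathcal N=\pi_*\tilde N^{a_2}$.
\end{proof}

\subsection{Proof of Lemma \ref{prop}(3)}
By right exactness we may assume that $\cP$ is elementary. Put $l=m-j$ and $\E'=G^0\otimes\wedge^{l-1}M\otimes L$. For a sheaf $\G$ on $S\times X$, write $\mathbb H^i(\G)=H^i(\G(-b)\otimes N^a)$.

The sheaves $\I_\Y$, $W\otimes\I_\Y$ and $S^iW\otimes\OO_\Y$, for $i\le\dim\Y+1$, are tame and do not depend on $\cP$. Resolve them by \S\ref{basic}(\ref{reg})(a), and use the K\"unneth formula, \eqref{tamevan}, \eqref{Evan} and $n-b\to\infty$. For a large constant $a$, independent of $\cP$, each such sheaf $\F$ satisfies
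\begin{equation}\label{three}
\mathbb H^{>q}(\F\otimes\E^{l-i})=\mathbb H^{>q}(\F\otimes\E')=\mathbb H^{>0}(\F\otimes G/G^0)=0
\end{equation}
for constant $i\ge0$. We also take $a$ so large that Proposition \ref{famvan} gives $\mathbb H^q(\E^l_\Y)=0$, and that $N^a$ and $\I_\Y\otimes N^a$ have no higher direct images on $X$.

Let $W^0$ be the kernel of the surjection $W\to\I_\Y\otimes L$ on $S\times X$, and let
\[
\tilde\E=(G\otimes W\otimes\wedge^{l-1}V)/(G^0\otimes W^0\otimes\wedge^{l-1}M).
\]
By \eqref{cone}, taken over the base $S$, the map of the lemma is the map $\mathbb H^q(\tilde\E)\to\mathbb H^q(\E^l)$ induced by the wedge product. There is an exact sequence
\begin{equation}\label{tilde}
0\to\I_\Y\otimes\E'\to\tilde\E\to W\otimes\E^{l-1}\to0 .
\end{equation}
On $\Y$ we have $V_\Y=V/W$ and $M_\Y=M|_\Y/W$. The Koszul resolutions of their exterior powers give an exact complex
\[
\cdots\to S^2W\otimes\E^{l-2}|_\Y\to W\otimes\E^{l-1}|_\Y\to\E^l|_\Y\to\E_\Y^l\to0 .
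\]
By \eqref{three}, \eqref{tilde} and $\mathbb H^q(\E_\Y^l)=0$, the three maps
\[
\mathbb H^q(\tilde\E)\to\mathbb H^q(W\otimes\E^{l-1})\to\mathbb H^q(W\otimes\E^{l-1}|_\Y)\to\mathbb H^q(\E^l|_\Y)
\]
are surjective. So, modulo the image of $\mathbb H^q(\tilde\E)$, every class in $\mathbb H^q(\E^l)$ comes from $\mathbb H^q(\I_\Y\otimes\E^l)$. By \eqref{E2} and \eqref{three}, it then comes from $\mathbb H^q(\I_\Y\otimes\E')$. By \eqref{tilde}, the inclusion $\I_\Y\otimes\E'\subset\E^l$ factors through $\tilde\E$. This proves the lemma, and with it Theorem \ref{A}. \qed

\section{Proof of Theorem \ref{C}}

For a simple jacobian, $d=\gamma=g$. The lower bounds on $n$ in the proof of Theorem \ref{A}(2) come from Serre's theorems for finite schemes of bounded length and for curves of degree $g$. They are uniform in the bounded family of p.p.a.v.'s of dimension $g$. This proves (1) $\Rightarrow$ (2), and (2) $\Rightarrow$ (3) is trivial.

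For (3) $\Rightarrow$ (1) we show that, for $n\ge n_0(g)$, property $N_{ng}$ holds on every p.p.a.v.\ with $d\ge g+1$. Let $\mathcal X\to S$ be an abelian scheme over a base of finite type, with a line bundle $H$, whose fibres are all the p.p.a.v.'s of dimension $g$. Since $S$ is noetherian, it suffices to find a bound valid on a neighbourhood of a given point $s$ with $d\ge g+1$.

By Step 1 there is $C$ such that, on $\mathcal X_s$ and for large $n$,
\begin{equation}\label{unif}
H^{>0}(\wedge^kM(t))=0\quad\text{if}\quad t\ge t_k:=\lceil(k+C)/(g+\tfrac34)\rceil .
\end{equation}
Fix such a pair $(k,t)$. Let $\K$ be the anti-invariant part of the derived direct image of $\I_k\otimes\pr_0^*H^t$ on the relative symmetric product $\mathcal X^{(k)}$. On every fibre, the cohomology of $\wedge^kM(t)$ is that of $\K\otimes H_k^n$. So \eqref{unif} says that $\K_s$ lies in degrees $\le0$. By Nakayama's lemma and properness, so does $\K$ over a neighbourhood of $s$. Relative Serre vanishing then gives \eqref{unif} on this neighbourhood, with a uniform bound on $n$.

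Apply this to finitely many pairs $(k,t)$. We find $c'$, depending only on $g$, with the following property. Given $k_0$, on a neighbourhood of $s$ and for uniformly large $n$, tensoring with $\wedge^kM(t_k+c')$, $k\le k_0$, does not increase regularity with respect to $H^3$. Choose $k_0$ with $t_{k_0}+c'\le k_0/(g+\frac12)$. Split exterior powers into blocks of size $k_0$, as in Lemma \ref{quadr}. We get $H^{>0}(\wedge^kM(t))=0$ for all $k$ and all $t\ge k/(g+\frac12)+O(1)$. For large $n$ this includes all $k\le ng+1$ and $t\ge n$. \qed

\section{Remarks, variants and conjectures}

\subsection{Elliptic factors}
A polarized abelian variety has $d=1$ exactly when it has a principally polarized elliptic factor, and then $\gamma=1$. By Theorem \ref{A}, these are precisely the polarized abelian varieties for which Pareschi's bound $p\le n-3$ is optimal for large $n$. Thus the varieties characterized in \cite{AP} form the first of the loci defined by the value of $d$. Among simple p.p.a.v.'s, jacobians come first.

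\subsection{Rational curves}
Theorem \ref{A}(2) is false without the assumption $\gamma\ge1$. For instance, $\OO_{\mathbb P^2}(n)$ satisfies $N_{3n-3}$ (see \cite{OP}), although $d=1$ and $\gamma=0$. Our argument does not determine the exact range when $\gamma=0$.

\subsection{Small powers}
The proof gives no explicit lower bound on $n$, and the formula can fail for small $n$. On the jacobian of a curve of genus $2$, it would predict $N_1$ for $3\Theta$. But the ideal of this surface in $\mathbb P^8$ has dimension $9$ in degree two and $84>9\cdot9$ in degree three. We conjecture that $n_0(g)$ in Theorem \ref{C} can be chosen independent of $g$.

\end{document}
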